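\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\N}{\mathbb{N}}
\newcommand{\cG}{\mathbb{G}}\newcommand{\ot}{\otimes}
\newcommand{\cY}{\mathcal{Y}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\mathbf{e}}\newcommand{\ii}{\mathrm{i}}
\newcommand{\al}{\alpha}\newcommand{\tal}{\tilde{\alpha}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
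\newcommand{\SU}{\operatorname{SU}}\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf Compact quantum groups of Kac type that are monoidally
equivalent with $\PSU_q(n)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove, for all $n\ge2$ and $q>0$, that $\PSU_q(n)$ is monoidally
equivalent with a compact quantum group of Kac type if and only if
$q^2+q^{-2}$ is an integer. We also find such a quantum group for $\SU_q(n)$
when $q-q^{-1}$ is an integer and $n$ is prime to $6(q-q^{-1})$. For $n\ge3$
and $q\ne1$, the duals of these quantum groups have property (T). The
construction uses Stark units of real quadratic fields.
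\end{abstract}

\section*{Introduction}

Since Bichon, De Rijdt and Vaes introduced monoidal equivalence in
\cite{BDRV}, one of its main uses has been a phenomenon in rank one. For
$q\ne1$, the quantum group $\SU_q(2)$ is coamenable and not of Kac type. For
suitable $q$, it is nevertheless monoidally equivalent with a free orthogonal
quantum group of Kac type. Likewise, $\PSU_q(2)$ is monoidally equivalent with
the quantum permutation group on $N$ points when $(q+q^{-1})^2=N$. In
\cite{DRVV}, De Rijdt and Vander Vennet transported actions and probabilistic
boundaries along monoidal equivalences. They obtained the Poisson boundary for
every quantum group in the monoidal class of a $q$-deformation. Their
non-amenable examples have rank one, and one would like to know what these
classes contain in higher rank.

Neshveyev and Yamashita \cite{NY} classified the members of the class of
$\SU_q(n)$, $q\ne1$, whose representations have the classical dimensions. None
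of them is of Kac type. The opposite extreme became important through the work
of Arano \cite{A1,A2} and of Popa and Vaes \cite{PV}. They showed that for
$n\ge3$ and $q\ne1$, a member of Kac type would have a dual with property (T).
Vaes and Valvekens \cite{VV} describe the existence of such a member, for any
$n\ge3$, as wide open, and relate it to exotic Hecke symmetries in the sense of
Gurevich \cite{Gu}. The only example of higher rank that we know from the
literature has type $B_2$. It exists for a single value of $q$ and comes from
Jaeger's spin model on the Higman--Sims graph, see \cite{Ku}.

In this article, we solve the problem completely for the projective quantum
groups, in every rank. Theorem \ref{main} says that
\begin{quote}\it
$\PSU_q(n)$ is monoidally equivalent with a compact quantum group of Kac type
if and only if $q^2+q^{-2}\in\Z$.
\end{quote}
The condition does not depend on $n$. In Theorem \ref{mainSU}, we answer the
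question of Vaes and Valvekens for $\SU_q(n)$ itself, for every $n$ prime to
$6$ and infinitely many $q$. We do not determine all possible $q$ in that case.

When $q^2+q^{-2}$ is an integer larger than $2$, the number $q^2$ is a unit in
a real quadratic field. Radchenko and Wheeler \cite{RW1} recently proved that
certain values of Faddeev's quantum dilogarithm, related to the Stark units of
this field, are algebraic and satisfy a finite pentagon relation. This relation
goes back to Izumi's work on near-group categories \cite{Iz}. We combine it with
the symmetry given by the unit $q^2$ and obtain a representation of the Hecke
algebra. Our guide is an analogy with Gauss sums and with the lattices of
Cartwright and Steger \cite{CS}. The quadratic Hecke relation is a form of the
twisted convolution identity of Appleby, Flammia and Kopp \cite{AFK1}, which
was deduced from the pentagon relation in \cite{RW1,AFK2}. We show that the
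braid relation holds as well. The ambient algebras are of the kind used by
Goldschmidt and Jones \cite{GJ}.

To obtain a \emph{compact} quantum group, we need a Galois conjugate of the
dilogarithm values to have modulus one. This is predicted by Stark's
conjecture, see \cite{AFK1}, and it appears as a conjecture in \cite{HLLPR}. We
prove it in Theorem \ref{unitary}. A recent preprint \cite{RW2} concerns
reciprocity laws for Stark units. We have not been able to consult it, and it
may well contain Theorem \ref{unitary}, for which we therefore claim no
priority. Our proof rests on a trace formula which extends the residue
calculus of \cite{RW1}; traces of this kind are also studied in \cite{GRW}. We
use the factorization of state integrals as in \cite{GK}, and the classical
argument of Dwork and Deligne that bounds eigenvalues by the radius of
convergence of a zeta function.

Sections 3 and 4 prove Theorem \ref{unitary}. The later sections use them only
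through Corollary \ref{cor.F}.

\section{Notations}

We write $\N=\{0,1,\dots\}$, $\e(z)=\exp(2\pi\ii z)$ and
$[m]=(q^m-q^{-m})/(q-q^{-1})$. The bounded operators on a Hilbert space $H$ are
denoted by $\cL(H)$, the trace by $\Tr$ and normalized traces by $\tr$. The
transpose of a matrix $J$ is $J^{\sf t}$. We regard $\overline\Q$ as a subfield
of $\C$. For $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$, we define
$\chi(\sigma)\in\widehat\Z^\times$ by $\sigma(\zeta)=\zeta^{\chi(\sigma)}$ for
all roots of unity $\zeta$.

\section{Preliminaries}

\subsection*{Fiber functors and the quantum groups $\SU_q(n)$}

By \cite[Proposition 3.12]{BDRV}, a unitary fiber functor $\Theta$ on the
representation category of a compact quantum group defines a monoidally
equivalent compact quantum group, whose representations act on the spaces
$\Theta(x)$. The latter is of Kac type if and only if $\dim\Theta(x)=\dim_q(x)$
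for all $x$.

Since $\SU_q(n)\cong\SU_{1/q}(n)$ and $\SU_1(n)$ is a group, we take $q>1$ from
now on. Let $X$ be the fundamental representation and put $d=\dim_q X=[n]$. Let
$e$ be the projection of $X\ot X$ onto the antisymmetric square and put
$\mathsf R=[2]e-q^{-1}$. We use the following standard facts \cite{Ji,Pi}. The
copies $\mathsf R_1,\dots,\mathsf R_{m-1}$ of $\mathsf R$ generate
$\End(X^{\ot m})$, are self-adjoint and satisfy the \emph{Hecke relations}
\begin{equation}\label{hecke}
\mathsf R_i^2=(q-q^{-1})\mathsf R_i+1,\quad
\mathsf R_i\mathsf R_{i+1}\mathsf R_i=\mathsf R_{i+1}\mathsf R_i\mathsf R_{i+1},
\quad \mathsf R_i\mathsf R_j=\mathsf R_j\mathsf R_i\ \ (|i-j|>1).
\end{equation}
The normalized categorical trace is faithful and satisfies
\begin{equation}\label{markov}
\tr(T\,\mathsf R_m)=-q^{-n}d^{-1}\tr(T)\qquad\text{for }T\in\End(X^{\ot m}).
\end{equation}
By Ocneanu's theorem \cite[Theorem 5.1]{Jo}, this property determines a
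normalized trace on the Hecke algebras. There is an isometric intertwiner $\nu$
from the trivial representation to $X^{\ot n}$. The projection $\nu\nu^*$ is a
polynomial in the $\mathsf R_i$ over $\Q(q)$, and
$(1_X\ot\nu^*)(\nu\ot1_X)=\pm d^{-1}$. There are no non-zero intertwiners
between $X^{\ot m}$ and $X^{\ot m'}$ unless $m\equiv m'$ modulo $n$. The
irreducible representations of $\PSU_q(n)$ are those contained in the tensor
powers of $X^{\ot n}$.

\subsection*{Faddeev's quantum dilogarithm}

Up to the end of Section 5, we assume that $\tau:=q^2$ satisfies
$\tau+\tau^{-1}=t\in\Z$. So $t\ge3$. Put
$$K=\Q(\tau),\qquad L=\Z+\tau\Z,\qquad\xi=\e(\tau)=\e(-1/\tau).$$
As $\tau$ is a quadratic irrational, $|1-\xi^m|\ge c/m$ for some $c>0$ and all
$m\ge1$. Hence
$$E(T)=\exp\Bigl(-\sum_{m\ge1}\frac{T^m}{m(1-\xi^m)}\Bigr)$$
is holomorphic on the unit disc, and $E(T)=(1-T)E(\xi T)$. The function
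$\Phi(z)=E(\e(z))/E(\e(z/\tau))$ on the upper half plane extends
meromorphically to $\C$. It is Faddeev's quantum dilogarithm, denoted by
$\Phi_{S,0,0}(z;\tau)$ in \cite[\S2.1]{RW1}. Its zeros and poles lie in
$L\setminus\{0\}$ and, for a root of unity $\omega$,
\begin{gather}
\Phi(z+\tau)=\frac{\Phi(z)}{1-\e(z)},\qquad
\Phi(z-1)=(1-\e(z/\tau))\Phi(z),\label{diff}\\
\Phi(z+\tau-1)\Phi(-z)=\omega\,\e\Bigl(-\frac{z^2}{2\tau}-\frac z2+\frac z{2\tau}\Bigr),
\qquad\overline{\Phi(z)}=\Phi(\tau-1-\bar z)^{-1}.\label{refl}
\end{gather}
In particular, $\Phi(0)^2=\omega\tau$ is an algebraic unit. The series for $E$
gives, for $p\ge1$,
\begin{equation}\label{mult}
\Phi(pz)=\prod_{0\le m,m'<p}\Phi\bigl(z+(m\tau-m')/p\bigr).
\end{equation}

\subsection*{Chains and finite quantum dilogarithms}

\begin{definition}
A \emph{chain} is a finite or two-sided infinite sequence $(z_j)$ of complex
numbers with $\e(z_{j+1}/\tau)=\e(z_j)$. We denote by $\cY_r$ the group of
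chains $(z_1,\dots,z_r)$ modulo the chains $S_j$, $1\le j<r$, which have the
entries $\tau,-1$ in the positions $j,j+1$ and zeros elsewhere.
\end{definition}

For $w=(z_j)$ and $y=(y_j)$ in $\cY_r$, the following are well defined:
$$x(w)=\e(z_r),\quad\tx(w)=\e(z_1/\tau),\quad
\rho(w)=\sum_j\tau^{j-r-1}z_j,\quad\cB(w,y)=\prod_j\e(z_jy_j/\tau).$$
The $S_j$ change the integers $z_j-z_{j+1}/\tau$ by the rows of an invertible
tridiagonal matrix. So $\cY_r$ has finitely many components. Each of them is a
line $w+(\tau^{j-r}z)_j$, $z\in\C$, which we identify with $\C$ through $\rho$.
Along it, $\cB(\,\cdot\,,y)$ is a multiple of $\e(z\rho(y))$.

Put $\al=(0,\dots,0,\tau)$, $\tal=(-1,0,\dots,0)$ and $S=\al+\tal$. Then
$\rho(\al)=1$, $\rho(\tal)=-\tau^{-r}$, and $(x,\tx)$ takes the values
$(\xi,1)$ and $(1,\xi)$ at $\al$ and $\tal$. The homomorphism $(x,\tx)$ is
injective. Indeed, if one entry of a chain lies in $L$, all of them do. So, by
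adding multiples of the $S_j$, we bring an element of the kernel to a form with
$\e(z_j)=\e(z_j/\tau)=1$, that is $z_j=0$, for all $j$. It follows that the
chains with entries in $L$ form the subgroup $\Z\al+\Z\tal$.

By \eqref{diff}, $\Phi_r(w)=\prod_j\Phi(z_j)$ is a meromorphic function on
$\cY_r$, and
\begin{equation}\label{diffr}
\Phi_r(w+\al)=\frac{\Phi_r(w)}{1-x(w)},\quad
\Phi_r(w+\tal)=(1-\tx(w))\Phi_r(w),\quad
\cB(\al,y)=x(y),\quad\cB(\tal,y)=\tx(y)^{-1}.
\end{equation}
Since $\Phi_r(0)=\Phi(0)^r$, the poles of $\Phi_r$ are the points
$m\al+m'\tal$ with $m>0\ge m'$, and its zeros are those with $m\le0<m'$. All of
them are simple. Also, $\Phi_r(S)=\tau^{-r}\Phi_r(0)$.

An element of $\cY_r$ with $x=\tx$ is given by an $r$-periodic real chain. We
say that a periodic chain \emph{represents} the class of $z_0$ modulo $L$. This
gives an isomorphism
$$\{w\in\cY_r\mid x(w)=\tx(w)\}/\Z S\ \cong\ G_r:=(\tau^r-1)^{-1}L/L\ \subset K/L.$$
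For surjectivity, note that if $(\tau^{-r}-1)z=u_1\tau+u_2$ with $u_i\in\Z$,
then $(\tau^{j-r}z)_j+u_1\al$ represents $z$. The group $G_r$ has order
$N_r=\tau^r+\tau^{-r}-2$. We denote by $g$ the multiplication by $\tau$ on
$K/L$; it is the shift on chains. The function $\Phi_r$ descends to
$G_r\setminus\{0\}$, and we keep the value $\Phi(0)^r$ at $0$. Then
\begin{equation}\label{tower}
\Phi_r(gu)=\Phi_r(u),\qquad\Phi_{rm}(u)=\Phi_r(u)^m\qquad(u\in G_r).
\end{equation}
The integers $n_j=z_j-z_{j+1}/\tau$ identify $G_r$ with $\Z^r/C\Z^r$, where
$C=t-\mathsf s-\mathsf s^{-1}$ and $\mathsf s$ is the cyclic shift. In these
coordinates, $\cB$ becomes $\e(n^{\sf t}C^{-1}n')$. So $\cB$ is a nondegenerate
bicharacter on $G_r$.

\begin{lemma}\label{distribution}
Let $p$ be prime and $u\in G_r$ with $pu\ne0$. Then
$\Phi_r(pu)=\prod_O\Phi_{r|O|}(u+v_O)$, where $O$ runs through the
$g^r$-orbits in $p^{-1}L/L$ and $v_O\in O$.
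\end{lemma}
\begin{proof}
The points of $p^{-1}L/L$ are represented by the chains
$((m_j\tau-m_{j-1})/p)_j$, where $0\le m_j<p$ and $m_{j+1}\equiv tm_j-m_{j-1}$
modulo $p$. For each $j$, every pair $(m_j,m_{j-1})$ occurs once. Apply
\eqref{mult} to $r$ consecutive entries of a chain representing $u$ and group
the factors by orbits.
\end{proof}

The following are Theorems 1 and 2 of \cite{RW1} for
$\gamma=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)^r$. By
Proposition 2(ii) of that article, its $F^\pm_\gamma(u_1,u_2)$ is a $24$-th
root of unity times the value of $\Phi_r$ at the chain
$(\tau^{j-r}z)_j+u_1\al$ above, whenever this chain is non-zero in $G_r$.

\begin{theorem}[Radchenko--Wheeler]\label{RW}
The values of $\Phi_r$ on $G_r$ are algebraic. There are a $24$-th root of
unity $\mu$ and a function $u\mapsto\la u\ra$ from $G_r$ to the roots of unity
with the following properties.
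\begin{itemize}
\item $\la u,v\ra:=\la u+v\ra\la u\ra^{-1}\la v\ra^{-1}$ is a nondegenerate
bicharacter and $\la u,u\ra=\la u\ra^2$.
\item Put $F^\pm(0)=\tau^{\pm r/2}$ and $F^\pm(u)=\mu\Phi_r(u)$ for $u\ne0$.
Then $F^+(u)F^-(-u)=\la u\ra^{-1}$ and
$$\frac1{\sqrt{N_r}}\sum_{w\in G_r}\la w,u\ra\frac{F^+(w)}{F^-(w+v)}
=\frac{F^+(u+v)}{F^-(u)F^-(v)}\qquad\text{for }(u,v)\ne(0,0).$$
\end{itemize}
\end{theorem}

\section{A trace formula}

\begin{notation}\label{data}
Fix $s\ge1$ and $y\in G_s$. Fix disjoint finite multisets $D,D'$ in $K/L$ that
are invariant under $g^s$ and satisfy $k:=|D|>|D'|$. In each $g^s$-orbit $O$,
we represent one point by a chain of period $s|O|$ and the other points by its
shifts. We represent $y$ by an $s$-periodic chain with positive entries, which
is possible since we may add the constant chain $\tau-1$. For a multiple $r$ of
$s$, we truncate all these chains to the indices $1,\dots,r$ and put
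$$f_r(w)=\cB(w,y)\prod_{a\in D}\Phi_r(w+a)\prod_{b\in D'}\Phi_r(w+b)^{-1}
\qquad(w\in\cY_r).$$
By \eqref{diffr}, this defines a function on $G_r$ away from $-D\cup-D'$. If
$u+a=0$ in $G_r$, we read $\Phi_r(u+a)$ as $\Phi_r(0)$. If $u+b=0$, we read
$\Phi_r(u+b)$ as $\Phi_r(S)$. We denote by $f_r^\vee$ the function $1/f_r$ on
$G_r$, with these two conventions interchanged.
\end{notation}

\begin{theorem}\label{trace}
There is a $k\times k$ matrix $\Omega$ such that
\begin{equation}\label{tr1}
\sum_{u\in G_{sm}}f_{sm}(u)=(1-\tau^{-sm})\Tr(\Omega^m)\qquad\text{for all }m\ge1.
\end{equation}
If the points of $D$ are distinct and $y\ne0$, then $\Omega$ is invertible and
\begin{equation}\label{tr2}
\det\Omega=\pm\,\Phi_s(y)^{-1}\prod_{a\in D}f_s(-a),\qquad
\sum_{u\in G_s}f_s^\vee(u)=(\tau^s-1)\Tr(\Omega^{-1}),
\end{equation}
where $f_s(-a)$ is the value at the point $-a$ of $\cY_s$.
\end{theorem}

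\subsection*{The matrix $\Omega$}

We first work with arbitrary parameters $a_1,\dots,a_k,b_1,\dots,b_l,y\in\cY_r$,
where $l<k$ and $\pm(a_i-b_j)\notin\N\al-\N\tal$. Put
$f(w)=\cB(w,y)\prod_i\Phi_r(w+a_i)\prod_j\Phi_r(w+b_j)^{-1}$ and
$$x_i=x(a_i),\quad T=x(y),\quad P(z)=\prod_i(1-x_iz),\quad
Q(z)=\prod_j(1-x(b_j)z).$$
Define the $k\times k$ matrix $J$ by
$$\frac{P(z)Q(z')-Q(z)P(z')}{1-z/z'}=\sum_{i,j=0}^{k-1}J_{ij}\,z^i(z')^{j+1}.$$
A tilde on any of these objects means that $x$ is replaced by $\tx$. By
\eqref{diffr}, the function $f_0=f/(P(x)\tilde Q(\tx))$ satisfies
\begin{equation}\label{f0}
f_0(w+\al)=T\,\frac{Q(x)}{P(\xi x)}f_0(w),\qquad
f_0(w-\tal)=\tilde T\,\frac{\tilde Q(\tx)}{\tilde P(\xi^{-1}\tx)}f_0(w).
\end{equation}
Its poles lie among the \emph{right points} $-a_i+\N\al-\N\tal$ and the
\emph{left points} $-b_j-\N\al+\N\tal$.

Suppose that $\rho(y)\notin(-\infty,0]$, and take $\vartheta\in(0,\pi)$ with
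$\im(e^{\ii\vartheta}\rho(y))>0$. Let $\cC$ consist of one path in each
component, coming in from the direction $-\pi/4$ and leaving in the direction
$\vartheta$, with the right points on its right and the left points on its
left. At the upper end, $f$ decays exponentially because $\Phi\to1$. At the
lower end, it has Gaussian decay by \eqref{refl}, because $k>l$. So we may
define
$$I_{ij}=\int_\cC f_0\,x^i\,\tx^{j+1}\,\frac{dx}{2\pi\ii x}\quad(0\le i,j<k),
\qquad\Omega=I\tilde J^{\sf t}.$$
This matrix is holomorphic in the parameters, and symmetric in the $a_i$ and in
the $b_j$.

The relations \eqref{diffr} are preserved when we interchange $(x,\al)$ with
$(\tx,\tal)$ and invert $\Phi_r$ and $\cB$. After this interchange, the same
definition produces a matrix $\Omega^\vee$ from $1/f$. Its contour runs
downwards, from a direction $\vartheta$ with $\im(e^{\ii\vartheta}\rho(y))<0$
to the direction $-3\pi/4$. The matrix $\Omega^\vee$ is holomorphic for
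$\rho(y)\notin[0,\infty)$.

\begin{lemma}\label{factor}
Suppose that the numbers $|x(a_i)|,|x(b_j)|$ are distinct and that $\im\rho(y)$
is large. Put $P_m=\prod_{i\ne m}(1-x_i/x_m)$ and
$$c_m^\pm(n)=\prod_{h=0}^{n-1}\frac{Q(\xi^{\pm h}/x_m)}{P(\xi^{\pm(h+1)}/x_m)},
\qquad W_{im}=\frac1{P_m}\sum_{n\ge0}c_m^+(n)\,T^n(\xi^n/x_m)^i.$$
Then $\Omega=W\diag(f(-a_m))\,\tilde W^{-1}$ and $\Omega^\vee=\Omega^{-1}$.
\end{lemma}
\begin{proof}
The points $1,\xi,\dots,\xi^n$ are $c/n$-separated. Hence
$\prod_{h=1}^n|1-\xi^h|\ge c_1^n$ for some $c_1>0$. A bound of the same form
holds for $\prod_{h=1}^n|1-\xi^hz|$, uniformly on any ray that stays at an
angle at least $c_2/n$ from the points $\xi^{-h}$. The first bound shows that
$W$ and
$$W'_{jm}=\frac1{Q(1/x_m)}\sum_{n\ge0}c_m^-(n)\,T^n(\xi^{-n}/x_m)^{j+1}$$
converge for small $T$.

Take a contour $\cC'$ with the same ends as $\cC$, to the right of all left
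points, which is vertical at the heights of all poles and avoids the poles. For
each $n$, a small horizontal translate $\cC_n$ of $\cC'$ makes the second bound
apply to all $z=x_mx(w)$ on its vertical parts. On the remaining parts, $Q/P$
is bounded. By \eqref{f0}, the integral over $\cC_n+n\al$ is then
$O((c_3|T|)^n)$, with $c_3$ independent of $y$. So $I$ equals $-2\pi\ii$ times
the sum of the residues at the right points. The residues at the $-a_m$ come
from the factor $1-x_mx$ of $P(x)$, and the others follow from \eqref{f0}. We
get
$$I=W\diag(f(-a_m))\,\tilde W'^{\sf t}.$$

It remains to show that $W^{\sf t}JW'=1$. Put $u_n=\xi^n/x_m$ and
$v_n=\xi^{-n}/x_{m'}$. The coefficient of $T^N$ in the entry $(m,m')$ is
$$\frac1{P_mQ(1/x_{m'})}\sum_{n+n'=N}c_m^+(n)c_{m'}^-(n')\,
\frac{P(u_n)Q(v_{n'})-Q(u_n)P(v_{n'})}{1-u_n/v_{n'}}.$$
The denominator does not depend on $n$. We have
\begin{equation}\label{tel}
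c_m^+(n)Q(u_n)=c_m^+(n+1)P(u_{n+1}),\qquad P(u_0)=0,
\end{equation}
and likewise for $c^-_{m'}$ and $v_n$. So the sum telescopes to zero, unless
$N=0$ and $m=m'$. In that case, the fraction is to be read as
$-u_0P'(u_0)Q(u_0)=P_mQ(1/x_m)$.

This proves the formula for $\Omega$. The same argument after the interchange
gives $\Omega^\vee=\tilde W\diag(f(-a_m)^{-1})W^{-1}$.
\end{proof}

The parameters of Lemma \ref{factor} contain an open subset of each connected
component of the parameter space, since only a locally finite union of complex
hypersurfaces has been excluded. By analytic continuation, we obtain three
identities.

\begin{enumerate}
\item Cut every chain into a first and a second segment. The values of $x$ on
the first segments are those of $\tx$ on the second, and $f(-a_m)$ is the
product of the corresponding numbers for the two segments. Hence
$\Omega=\Omega_{\rm second}\,\Omega_{\rm first}$.

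\item By \eqref{tel}, $\sum_nc_m^+(n)T^n(P-TQ)(u_n)=0$. So
$W(\xi T)=M(T)W(T)\diag(x_m)$, where $M(T)$ is the companion matrix of $P-TQ$
and $\det M(T)=(1-T)/\prod_m x_m$. Replacing $y$ by $y+S$ multiplies $f(-a_m)$
by $\tx_m/x_m$. Hence $\Omega(y+S)=M(T)\,\Omega(y)\,\tilde M(\tilde T)^{-1}$.

\item We have $\det W(\xi T)=(1-T)\det W(T)$, so $E(T)\det W(T)$ is constant.
At $T=0$, Vandermonde's formula gives the value $\prod_{i<m}(x_m-x_i)^{-1}$.
Since $E(T)/E(\tilde T)=\Phi_r(y)$,
$$\det\Omega=\Phi_r(y)^{-1}\prod_{i<m}\frac{\tx_m-\tx_i}{x_m-x_i}\ \prod_mf(-a_m).$$
\end{enumerate}

\subsection*{Proof of Theorem \ref{trace}}

Take the parameters of Notation \ref{data}, and let $\Omega_r$ be the matrix
for $\cY_r$. Put $\Omega=\Omega_s$. By identity 1, $\Omega_{sm}=\Omega^m$. We
now have $\tilde P=P$, $\tilde Q=Q$ and $\tilde T=T$. So the function
$\Psi=f_r/(1-x/\tx)$ satisfies
$$\Psi(w)-\Psi(w+S)=f_0(w)\sum_{i,j}J_{ij}\,x^i\tx^{j+1},\qquad\text{whence}\qquad
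\Tr\Omega_r=\Bigl(\int_\cC-\int_{\cC+S}\Bigr)\Psi\,\frac{dx}{2\pi\ii x}.$$
Let $\kappa$ be the indicator function of the right side of $\cC$. A pole $w$
of $\Psi$ contributes $-2\pi\ii(\kappa(w)-\kappa(w-S))$ times its residue.

If $w$ is a pole of $f_r$, then $w$ and $w-S$ are both right points or both
left points, and there is no contribution. Such a pole does not satisfy
$x=\tx$, because a point of $D\cup D'$ that lies in $G_r$ is represented by an
$r$-periodic chain. A point $w$ with $x=\tx$ contributes
$$(\kappa(w)-\kappa(w-S))\,f_r(w)/(1-\tau^{-r}).$$
Along an orbit $w+\Z S$, the first factor sums to $1$. The function $f_r$ is
constant on the orbit, except on an orbit through some $-a$ or $-b$. There it
has one value on $w-\N S$ and another on $w+S+\N S$, where $w=-a$ or $w=-b$.
Since $\kappa(-a)=1$ and $\kappa(-b)=0$, we obtain the values prescribed in
Notation \ref{data}. This proves \eqref{tr1}.

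Now suppose that the points of $D$ are distinct and that $y\ne0$. The $\tx_i$
are a permutation of the distinct numbers $x_i$, so identity 3 gives the first
formula of \eqref{tr2}. Choose $m$ with $\rho(y-mS)<0$. As $T\notin\xi^\Z$, all
the $M(\xi^hT)$ are invertible, and $\tilde M=M$. By identity 2 and the
relation $\Omega^\vee=\Omega^{-1}$ on the upper half plane,
$\Omega^\vee(y-mS)$ is conjugate to $\Omega^{-1}$. We apply the residue
computation to this matrix. The factor $1-\tau^{-s}$ becomes $1-\tau^s$. The
shift $S$ now moves away from the side of the points $-a$, so the sum along an
orbit is $-1$ and the two conventions are interchanged. This gives the second
formula. \qed

\section{Galois conjugates of modulus one}

Let $p$ be a prime and $|\cdot|_p$ an extension of the $p$-adic absolute value
to $\overline\Q$. By \eqref{tower}, we may define $\lambda:K/L\to\mathbb R$ by
$$\lambda(u)=\frac1r\log|\Phi_r(u)|_p\qquad\text{for }u\in G_r.$$
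This function is $g$-invariant and $\lambda(0)=0$. It is odd by Theorem
\ref{RW}. In the situation of Notation \ref{data}, a power of $f_{sm}(u)$ is a
unit times a product of values of $\Phi_R^{\pm1}$, where $R$ is a common period
of all the chains. So $f_{sm}(u)$ is algebraic and
\begin{equation}\label{val1}
\log|f_{sm}(u)|_p=sm\Bigl(\sum_{a\in D}\lambda(u+a)-\sum_{b\in D'}\lambda(u+b)\Bigr).
\end{equation}
Also $\log|f_s^\vee(u)|_p=-\log|f_s(u)|_p$. The chain $\sum_{a\in D}a$ is
$s$-periodic, so $\prod_a\cB(-a,y)$ is a root of unity. As $\lambda$ is odd,
the first formula of \eqref{tr2} gives in the same way
\begin{equation}\label{val2}
\log|\det\Omega|_p=-s\lambda(y)+s\sum_{a\in D,\,b\in D'}\lambda(a-b).
\end{equation}

\subsection*{Integrality}

\begin{lemma}\label{step}
Let $\ell$ be prime and suppose that $\lambda=0$ on $G_{s(\ell-1)!}$. Put
$\delta=|(\ell-1)!\,N_{s(\ell-1)!}|_p$. If $a\in G_{s\ell}$ satisfies
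$e^{s\lambda(a)}<\delta$, then $\lambda(a+u)=\lambda(a)$ for all $u\in G_s$.
\end{lemma}
\begin{proof}
Since $\lambda(a)<0$, the $g^s$-orbit $D$ of $a$ has $\ell$ points. Put
$\varphi(u)=\sum_{a'\in D}\lambda(u+a')$, which is $g^s$-invariant. Among the
finitely many $g^s$-invariant multisets of cardinality $\ell-1$, choose one on
which the sum of $\varphi$ is maximal. Call this maximum $\mathfrak m$, and let
$D'$ be the negative of this multiset. Apply Theorem \ref{trace} to $D,D'$ and
any $y\in G_s\setminus\{0\}$. By \eqref{val2}, $|\det\Omega|_p=e^{s\mathfrak m}$.

For $m<\ell$ and $u\in G_{sm}$, the terms with $b$ in \eqref{val1} vanish.
Hence $\log|f_{sm}(u)|_p$ is $s$ times the sum of $\varphi$ over the invariant
multiset $\{u,g^su,\dots,g^{s(m-1)}u\}$. Newton's formula reads
$$\det\Omega\cdot\Tr(\Omega^{-1})=\Tr\bigl(\textstyle\bigwedge^{\ell-1}\Omega\bigr)
=\displaystyle\frac1{(\ell-1)!}\sum_{\pi\in S_{\ell-1}}\operatorname{sgn}(\pi)
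\prod_{\text{cycles }c\text{ of }\pi}\Tr(\Omega^{|c|}).$$
For each $\pi$, the multisets attached to the cycles together have cardinality
$\ell-1$. By \eqref{tr1} and maximality, the right hand side has absolute value
at most $\delta^{1-\ell}e^{s\mathfrak m}$. So
$|\Tr(\Omega^{-1})|_p\le\delta^{1-\ell}$.

Write $f_s^\vee(u)=\cB(u,y)^{-1}h(u)$, where $h$ does not depend on $y$. By
\eqref{tr2}, the sums $\sum_u\cB(u,y)^{-1}h(u)$ with $y\ne0$ are bounded by
$\delta^{1-\ell}$. Fourier inversion gives $|h(u)-h(0)|_p\le\delta^{-\ell}$ for
$u\in G_s$. On the other hand,
$|h(u)|_p=e^{-s\varphi(u)}=e^{-s\ell\lambda(a+u)}$. So
$|h(0)|_p>\delta^{-\ell}$, and hence $|h(u)|_p=|h(0)|_p$.
\end{proof}

\begin{proposition}\label{units}
Suppose that $p$ is odd, that $\lambda=0$ on $G_6$, and that $p$ divides none
of the numbers $N_{6\cdot2^j}$. Then $\lambda=0$ on $K/L$.
\end{proposition}
\begin{proof}
We prove that $\lambda=0$ on $G_{6r}$, by induction on the largest prime factor
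$\ell$ of $r$ and on its exponent. So assume the statement for all $r=\ell^im$,
where $i$ is fixed and the prime factors of $m$ are smaller than $\ell$.
Suppose that $\lambda\ne0$ on $G_{6\ell^{i+1}m}$. Let $a$ be a point of this
group where $\lambda$ is minimal. Then $\lambda(a)<0$.

If $\ell=2$, we apply Lemma \ref{step} with $s=6\cdot2^i$, for which
$\delta=1$. If $\ell$ is odd, we take $s=6\ell^im2^j$. Because $p$ is odd,
$\delta$ is eventually constant in $j$, so the lemma applies for large $j$. In
both cases $\lambda(a+u)=\lambda(a)$ for $u\in G_6$. The group $G_6$ contains
$\frac12L/L$, and $2a\ne0$. Lemma \ref{distribution} now gives
$\lambda(2a)=4\lambda(a)<\lambda(a)$, which contradicts minimality.
\end{proof}

\subsection*{A congruence and its consequences}

\begin{proposition}\label{congruence}
Assume the hypotheses of Proposition \ref{units}. Assume also that $L/pL$ is a
field and that $p\nmid N_r$. Then $|\Phi_r(pu)-\Phi_r(u)^{p^2}|_p<1$ for all
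$u\in G_r\setminus\{0\}$.
\end{proposition}
\begin{proof}
Let $m$ be the order of $\tau^r$ in $L/pL$ and put $s=rm$. Then $G_s$ contains
$V=p^{-1}L/L$, and $|1-\tau^{-s}|_p<1$. Apply Theorem \ref{trace} to any
non-empty multiset $D$ in $G_s$, with $D'=\emptyset$ and $y=0$. By Proposition
\ref{units} and \eqref{val1}, all the $f_{sj}(v)$ have absolute value $1$.
Hence $|\Tr\Omega^j|_p\le|1-\tau^{-sj}|_p^{-1}=O(j)$. The rational function
$\sum_j\Tr(\Omega^j)z^j$ thus has no pole in the open $p$-adic unit disc, so
the eigenvalues of $\Omega$ have absolute value at most $1$. By \eqref{tr1},
\begin{equation}\label{zero}
\Bigl|\sum_{v\in G_s}\prod_{a\in D}\Phi_s(v+a)\Bigr|_p<1.
\end{equation}

Let $\phi$ be the reduction of $\Phi_s$ to the residue field, and let
$\Gamma\subset G_s$ be the group of translations that fix $\phi$. The
translates of $\phi$ vanish nowhere and separate the cosets of $\Gamma$. So the
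indicator function of $\Gamma$ is a polynomial in these translates without
constant term. By \eqref{zero}, $p$ divides $|\Gamma|$. Thus $\Gamma\cap V$ is
a non-zero $g$-invariant subgroup of $V$. As $L/pL$ is a field,
$V\subset\Gamma$.

It follows that $\Phi_s(u+v)\equiv\Phi_s(u)=\Phi_r(u)^m$ for all $v\in V$. The
set $V\setminus\{0\}$ consists of $(p^2-1)/m$ orbits of length $m$ under $g^r$.
Lemma \ref{distribution} concludes the proof.
\end{proof}

\begin{theorem}\label{unitary}
Let $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ satisfy
$\sigma(\tau)=\tau^{-1}$. For all $u\in G_r\setminus\{0\}$, we have
$$\sigma^2(\Phi_r(u))=\Phi_r(\chi(\sigma)u)\qquad\text{and}\qquad
|\sigma(\Phi_r(u))|=1.$$
\end{theorem}
\begin{proof}
The primes that divide some $N_{6\cdot2^j}$ have density zero. Indeed, for each
$i$, all but finitely many of them are such that $2^i$ divides the order of
$\tau$ modulo $p$, and then $p\equiv\pm1$ modulo $2^i$.

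Take a Galois number field that contains $\tau$, the $N_r$-th roots of unity
and the values of $\Phi_r$. By Chebotarev's theorem, $\sigma$ acts on it as the
Frobenius element at places above a set of primes $p$ of positive density.
These primes are inert in $K$ and $p\equiv\chi(\sigma)$ modulo $N_r$. So
Proposition \ref{congruence} applies at infinitely many such places, and it
gives $\sigma^2(\Phi_r(u))\equiv\Phi_r(u)^{p^2}\equiv\Phi_r(\chi(\sigma)u)$.
The first formula follows.

Let $c$ be complex conjugation. By \eqref{refl},
$c(\Phi_r(u))=\Phi_r(-u)^{-1}$. Put $c'=\sigma c\sigma^{-1}$, so that
$(\sigma c)^2=c'\sigma^2c$. Apply both sides to $\Phi_r(u)$, and use the first
formula for $\sigma c$ and for $\sigma$. With $v=-\chi(\sigma)u$, we find
$\Phi_r(v)=c'(\Phi_r(v))^{-1}$. This says that $\sigma^{-1}(\Phi_r(v))$ has
modulus one. Finally, replace $\sigma$ by $\sigma^{-1}$.
\end{proof}

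\begin{corollary}\label{cor.F}
Put $G=G_n$. There are a $g$-invariant quadratic form $\la\cdot\ra$ on $G$,
with the properties in the first item of Theorem \ref{RW}, and a $g$-invariant
function $F:G\to\overline\Q$ such that
\begin{gather}
F(0)=-q^{-n},\qquad|F(u)|=1\ \ (u\ne0),\qquad
F(u)=\la u\ra\,\overline{F(-u)},\label{F1}\\
\sum_{w\in G}F(w+v)\overline{F(w)}\,\la w,u\ra
=(q^n-q^{-n})\,F(u)F(v)\overline{F(u+v)}\qquad\text{for }(u,v)\ne(0,0).\label{F2}
\end{gather}
Moreover, $\sigma^2(F(u))=F(\chi(\sigma)u)$ whenever $\sigma(\tau)=\tau^{-1}$.
\end{corollary}
\begin{proof}
Fix $\sigma_0$ with $\sigma_0(\tau)=\tau^{-1}$, and define the sign
$\varepsilon$ by $\sigma_0(q^n)=-\varepsilon q^{-n}$. As
$\sqrt{N_n}=q^n-q^{-n}$, we have $\sigma_0(\sqrt{N_n})=\varepsilon\sqrt{N_n}$.
Put $F=\varepsilon\,\overline{\sigma_0(F^+)}$. By Theorem \ref{unitary},
$1/\sigma_0(F^-)=\varepsilon F$ on all of $G$. Applying $\sigma_0$ to Theorem
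\ref{RW} gives \eqref{F1} and \eqref{F2}, for the form $\sigma_0(\la\cdot\ra)$.
The function $F$ is $g$-invariant by \eqref{tower}, and so is the form by
\eqref{F1}. The last statement follows from Theorem \ref{unitary} for a
conjugate of $\sigma$, since $\sigma^2$ fixes the $24$-th roots of unity and
$q=(\sqrt{t+2}+\sqrt{t-2})/2$.
\end{proof}

\section{Representations of the Hecke algebra}

We keep the notation of Corollary \ref{cor.F}. Let $G^g$ be the subgroup fixed
by $g$ and put $A=(1-g)G$. This is the annihilator of $G^g$. Since
$|G^g|=N_1=(q-q^{-1})^2$, we have $|A|=d^2$. Also, $1+g+\dots+g^{n-1}=0$ on
$A$. The formula
$$\beta(a,(1-g)u)=\la a,u\ra\qquad(a\in A,\ u\in G)$$
defines a nondegenerate $g$-invariant bicharacter on $A$. From the
$g$-invariance of the form, we get
\begin{equation}\label{beta}
\beta(a,a)=\la a\ra,\qquad\beta(z,a)=\beta(a,-gz).
\end{equation}

\begin{proposition}\label{YB}
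Let $U_i(a)$, $a\in A$, be unitaries that satisfy
\begin{equation}\label{U}
U_i(a)U_i(z)=\beta(a,z)U_i(a+z),\qquad
U_i(a)U_{i+1}(z)=\beta(z,a)U_{i+1}(z)U_i(a),
\end{equation}
and suppose that $U_i(a)$ commutes with $U_j(z)$ for $|i-j|>1$. Then the
operators $R_i=d^{-1}\sum_{a\in A}F(a)U_i(a)$ are self-adjoint and satisfy the
Hecke relations \eqref{hecke}.
\end{proposition}
\begin{proof}
We have $U_i(a)^*=\la a\ra U_i(-a)$, so $R_i^*=R_i$ by \eqref{F1}. For $x\in A$
and $y\in G$, put
$$\Sigma(x,y)=\sum_{a\in A}F(a+x)\overline{F(a)}\,\la a,y\ra.$$
Average \eqref{F2} over $u\in y+G^g$. Unless $x=0$ and $y\in G^g$, we obtain
\begin{equation}\label{avg}
\Sigma(x,y)=\frac{q^n-q^{-n}}{|G^g|}\,F(x)\sum_{b\in G^g}F(y+b)\overline{F(x+y+b)}.
\end{equation}
Below, we write $x=(1-g)u$ and $z=(1-g)v$. By \eqref{beta},
$U_i(a+x)U_i(a)^*=\la a,gu\ra U_i(x)$. Hence
$$d^2R_iR_i^*=\sum_{x\in A}\Sigma(x,gu)\,U_i(x).$$
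For $x\ne0$, we have $F(gu+b)=F(u+b)$ and $u+b\ne0$. So
$\Sigma(x,gu)=(q^n-q^{-n})F(x)$. For $x=0$, the coefficient is
$d^2-1+q^{-2n}=d^2+(q^n-q^{-n})F(0)$. This proves the quadratic relation.

Similarly, \eqref{U} gives
\begin{align*}
d^3R_1R_2R_1^*&=\sum_{x,z}F(z)\,\Sigma(x,gu-gv)\,U_1(x)U_2(z),\\
d^3R_2R_1R_2^*&=\sum_{x,z}F(x)\,\la z,u\ra^{-1}\,\Sigma(z,gv-u)\,U_1(x)U_2(z).
\end{align*}
The coefficients agree for $x=z=0$. In all other cases \eqref{avg} applies to
both, and we have to show that
$$\sum_{b\in G^g}F(gu-gv+b)\overline{F(u-gv+b)}
=\la z,u\ra^{-1}\sum_{b\in G^g}F(gv-u+b)\overline{F(v-u+b)}.$$
We have $\la gv-u+b\ra/\la v-u+b\ra=\la-z,b-u\ra=\la z,u\ra$. By \eqref{F1},
the right hand side therefore equals $\sum_bF(u-v-b)\overline{F(u-gv-b)}$. As
$F(u-v-b)=F(gu-gv-b)$, this is the left hand side.
\end{proof}

\section{Monoidally equivalent quantum groups of Kac type}

\subsection{Construction of the fiber functors}

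\begin{definition}
Let $j\in\{1,n\}$ and $Y=X^{\ot j}$. A \emph{local representation of period
$j$} consists of a Hilbert space $H$ of dimension $d^j$ and unital
$^*$-homomorphisms $\theta:\End(Y^{\ot k})\to\cL(H^{\ot k})$ that preserve the
normalized traces and satisfy $\theta(T\ot T')=\theta(T)\ot\theta(T')$.
\end{definition}

\begin{lemma}\label{local}
Let $q^2+q^{-2}\in\Z$ and $\dim H=d^j$. Suppose that we have unitaries
$U_i(a)$, $1\le i<jk$, on every $H^{\ot k}$, as in Proposition \ref{YB}, with
$U_i(a)\ot1=U_i(a)$ and $1\ot U_i(a)=U_{i+j}(a)$. Suppose that
$\prod_iU_i(a_i)$ has trace zero unless all $a_i$ are zero. Then
$\theta(\mathsf R_i)=R_i$ defines a local representation of period $j$.
\end{lemma}
\begin{proof}
The normalized trace satisfies \eqref{markov} for the $R_i$, since
$F(0)=-q^{-n}$. So the $R_i$ and the $\mathsf R_i$ induce the same trace on the
Hecke algebra. Both traces are faithful on the image, and hence the two
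$^*$-representations have the same kernel.
\end{proof}

Let $\theta$ be a local representation. The projection $\theta(\nu\nu^*)$ has
rank $d^n\cdot d^{-n}=1$. Choose a unit vector $\eta$ in its range. The partial
isometry $w=(1_Y\ot\nu)(\nu^*\ot1_Y)$ has source $\nu\nu^*\ot1$ and range
$1\ot\nu\nu^*$. So there is a unitary $\mathsf u\in\cL(H)$ with
$$\theta(w)=(1\ot\eta)\,\mathsf u\,(\eta^*\ot1).$$
Composing $k$ shifted copies of $w$, we see that
$w_k=(1_{Y^{\ot k}}\ot\nu)(\nu^*\ot1_{Y^{\ot k}})$ is mapped to
$(1\ot\eta)\mathsf u^{\ot k}(\eta^*\ot1)$. Now
$w_k(1\ot T)=(T\ot1)w_k$ for $T\in\End(Y^{\ot k})$, and $w_{n/j}$ fixes
$\nu\ot\nu$. Therefore
\begin{equation}\label{u}
\mathsf u^{\ot k}\text{ commutes with }\theta(\End(Y^{\ot k})),\qquad
\mathsf u^{\ot n/j}\eta=\eta.
\end{equation}

\begin{proposition}\label{extend}
If $j=1$ and $\mathsf u=1$, then $\SU_q(n)$ is monoidally equivalent with a
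compact quantum group of Kac type. If $j=n$, the same holds for $\PSU_q(n)$,
without any condition on $\mathsf u$.
\end{proposition}
\begin{proof}
If $j=n$, conjugate $\theta$ on $H^{\ot k}$ by
$\mathsf u\ot\mathsf u^2\ot\dots\ot\mathsf u^k$. By \eqref{u}, the result is
again a local representation, with the same vector $\eta$. Its unitary is
$\mathsf u\cdot\mathsf u\cdot\mathsf u^{-2}=1$. So we may assume that
$\mathsf u=1$ in both cases.

For a non-zero intertwiner $T:Y^{\ot k}\to Y^{\ot k'}$, choose $m,m'\ge0$ with
$jk+mn=jk'+m'n$ and put
$$\Theta(T)=(\eta^{\ot m'}\ot1)^*\,
\theta\bigl(\nu^{\ot m'}(\nu^{\ot m})^*\ot T\bigr)\,(\eta^{\ot m}\ot1).$$
Because $\theta(\nu\nu^*\ot T')=\eta\eta^*\ot\theta(T')$, this does not depend
on the choice and defines a $^*$-functor extending $\theta$. Clearly
$\Theta(T\ot1)=\Theta(T)\ot1$ and $\Theta(\nu)=\eta$. Moreover,
$$\Theta(1_Y\ot\nu)=\theta(w)(\eta\ot1)=1\ot\eta.$$
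All intertwiners are generated by endomorphisms, the maps $\nu\ot1$ and their
adjoints. Hence $\Theta(1_Y\ot T)=1\ot\Theta(T)$ for all $T$. Passing to
subobjects and direct sums, we get a unitary fiber functor on the category
generated by $Y$. If $x\subset Y^{\ot k}$ is given by the projection $e_x$,
then $\dim\Theta(x)=d^{jk}\tr(e_x)=\dim_q(x)$.
\end{proof}

\subsection{The case of $\PSU_q(n)$}

\begin{theorem}\label{main}
Let $n\ge2$ and $q>0$. There is a compact quantum group of Kac type that is
monoidally equivalent with $\PSU_q(n)$ if and only if $q^2+q^{-2}\in\Z$.
\end{theorem}
\begin{proof}
We may assume that $q>1$. Suppose first that $q^2+q^{-2}\in\Z$. Consider the
twisted group algebra $\mathcal A$ of $A^n$, generated by unitaries
$V_0(a),\dots,V_{n-1}(a)$ with the relations of Proposition \ref{YB}. For a
monomial $M=\prod_iV_i(a_i)$, put $a_{-1}=a_n=0$ and $\delta_i=a_{i+1}-a_i$. By
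\eqref{U} and \eqref{beta},
\begin{equation}\label{comm}
MV_i(z)=\beta(z,g\delta_i-\delta_{i-1})\,V_i(z)M.
\end{equation}
If $M$ is central, then $\delta_{i-1}=g\delta_i$ for all $i$. So
$0=\sum_i\delta_i=(1+g+\dots+g^n)\delta_{n-1}=\delta_{n-1}$, and $M$ is scalar.
It follows that $\mathcal A=\cL(H)$ with $\dim H=d^n$, and that the non-scalar
monomials have trace zero.

Since $1+g+\dots+g^{n-1}=0$ on $A$, there is, for each $a\in A$, a unique
sequence $(a_i)$ with $a_{-1}=a_{n-1}=0$, $a_{n-2}=ga$ and
$\delta_{i-1}=g\delta_i$ for $0\le i\le n-2$. It has $a_0=-a$. Let $Z(a)$ be
the corresponding monomial in $V_0,\dots,V_{n-2}$. By \eqref{comm}, it commutes
with $V_0,\dots,V_{n-2}$, and
$$V_{n-1}(z)Z(a)=\beta(z,ga)^{-1}Z(a)V_{n-1}(z)=\beta(a,z)Z(a)V_{n-1}(z).$$
In particular, the $Z(a)$ commute with each other. So we can multiply them by
phases in such a way that $Z$ is a representation of $A$.

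On $H^{\ot k}$, let $U_{mn+i}(a)$ be $V_i(a)$ in leg $m+1$, for $0\le m<k$ and
$1\le i<n$. For $1\le m<k$, let $U_{mn}(a)$ be $Z(a)\ot V_0(a)$ in the legs $m$
and $m+1$. These unitaries satisfy the relations of Proposition \ref{YB}. If
$\prod_iU_i(a_i)$ has non-zero trace, each of its legs is scalar. The
$V_0$-component of the first leg is $-a_n$, so $a_n=0$ and then
$a_1=\dots=a_{n-1}=0$. Continuing leg by leg, all $a_i$ vanish. Lemma
\ref{local} and Proposition \ref{extend} now give the required quantum group.

Conversely, suppose that such a quantum group exists. Then all quantum
dimensions for $\PSU_q(n)$ are integers. For $X\ot\overline X$ and for the
symmetric power of degree $nk$, these are the Laurent polynomials
$$\tau^{1-n}(1+\tau+\dots+\tau^{n-1})^2\qquad\text{and}\qquad
\tau^{-kn(n-1)/2}\prod_{i=1}^{n-1}\frac{\tau^{nk+i}-1}{\tau^i-1}$$
in $\tau=q^2$, with integer coefficients. The first shows that $\tau$ is an
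algebraic unit. Both keep their values when $\tau$ is replaced by a conjugate
$\tau'$. The growth of the second as $k\to\infty$ gives $|\tau'|=\tau^{\pm1}$.
The first then gives equality in the triangle inequality for
$1+\tau'+\dots+\tau'^{n-1}$, so $\tau'>0$. Hence $\tau+\tau^{-1}$ is a rational
algebraic integer.
\end{proof}

\subsection{The case of $\SU_q(n)$}

\begin{theorem}\label{mainSU}
Let $q>0$ and suppose that $h=q-q^{-1}$ is an integer. If $n\ge2$ is prime to
$6h$, there is a compact quantum group of Kac type that is monoidally
equivalent with $\SU_q(n)$. Its fundamental representation has dimension $[n]$.
\end{theorem}
\begin{proof}
We may assume that $q>1$. Then $t=h^2+2$. As $n$ is odd, $d$ is an integer and
$A\cong L/dL$ as an $L$-module. We have $d\equiv n$ modulo $t-2$ and
$d\equiv\pm1$ modulo $t+2$, so $d$ is prime to $t^2-4$. It is also odd: if $t$
is odd, then $\tau$ has order $3$ modulo $2$, and $3\nmid n$. The integer
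$m=(q^n+q^{-n})/(q+q^{-1})$ satisfies $(t+2)m^2=h^2d^2+4$. So
$t^2-4=h^2(t+2)$ is a square modulo $d$.

It follows that $A=A_+\oplus A_-$ with $A_\pm\cong\Z/d\Z$, where $g$ acts by
scalars $\gamma^{\pm1}$ and $\gamma^2-1$ is invertible modulo $d$. As $\beta$
is $g$-invariant, it is trivial on $A_+\times A_+$ and on $A_-\times A_-$. Put
$H=\ell^2(A_+)$, with basis $(e_c)$, and define
$$V(a)e_c=\beta(a_-,c)\,e_{c+a_+},\qquad V'(a)e_c=\beta(c-a_+,a_-)\,e_{c-a_+}.$$
Then
\begin{gather*}
V(a)V(z)=\beta(a_-,z_+)V(a+z),\qquad V'(a)V'(z)=\beta(a_+,z_-)V'(a+z),\\
V'(a)V(z)=\beta(z,a)V(z)V'(a),
\end{gather*}
and $\Tr V(a)=0$ for $a\ne0$. So the unitaries $U_i(a)=V(a)\ot V'(a)$, in the
legs $i$ and $i+1$, satisfy the hypotheses of Lemma \ref{local} with $j=1$. By
Proposition \ref{extend}, it remains to prove that $\mathsf u=1$.

We first show that $\mathsf u$ is scalar. Let $\mathsf t_c$ be translation by
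$c$ on $H$, and let $\mathsf m$ be multiplication by a character of $A_+$. On
$H^{\ot k}$, the operators $\mathsf m^{\ot k}$ and
$\Lambda_k(c)=\mathsf t_c\ot\mathsf t_{g^{-1}c}\ot\dots\ot\mathsf t_{g^{1-k}c}$
commute with all $U_i(a)$, by \eqref{beta}. The permutation $g^{\ot k}$
commutes with all $R_i$, because $F$ and $\beta$ are $g$-invariant. For $k=n$,
the vector $\eta$ is thus an eigenvector of all these operators. Since
$g^{\ot n}$ conjugates $\Lambda_n(c)$ to $\Lambda_n(gc)$, these two have the
same eigenvalue. Now $\theta(w)$ commutes with $\mathsf m^{\ot(n+1)}$ and with
$$\Lambda_{n+1}(c)=\mathsf t_c\ot\Lambda_n(g^{-1}c)=\Lambda_n(c)\ot\mathsf t_c.$$
So $\mathsf u$ commutes with all $\mathsf m$ and $\mathsf t_c$, and hence
$\mathsf u=\zeta1$. By \eqref{u}, $\zeta^n=1$.

The scalar $\zeta$ is determined by
$\theta(w)=\zeta\,\Pi\,\theta(\nu\nu^*\ot1)$, where $\Pi$ moves the last leg of
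$H^{\ot(n+1)}$ to the front. Both $\nu\nu^*$ and
$w=\pm d\,(1\ot\nu\nu^*)(\nu\nu^*\ot1)$ are polynomials in the $\mathsf R_i$
over $\Q(q)$. Let $\sigma(\tau)=\tau^{-1}$, and apply $\sigma^2$ to all matrix
entries. By Corollary \ref{cor.F}, this has the same effect on the $R_i$ as
conjugation by a tensor power of the permutation
$e_c\mapsto e_{\chi(\sigma)^{-1}c}$. That operator commutes with $\Pi$. Hence
$\zeta^{\chi(\sigma)^2}=\zeta$. These $\sigma$ generate
$\operatorname{Gal}(\overline\Q/\Q)$, so $\zeta^{k^2}=\zeta$ for every $k$
prime to $n$. With $k=2$ we get $\zeta^3=1$, and therefore $\zeta=1$.
\end{proof}

\begin{remark}
For $q=(1+\sqrt5)/2$, Theorem \ref{mainSU} applies to every $n$ prime to $6$.
For $n=5$ and $n=7$, it gives quantum groups of Kac type with the fusion rules
of $\SU(n)$, whose fundamental representations have dimensions $11$ and $29$.
\end{remark}

\section{Applications to property (T) and Poisson boundaries}

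Let $n\ge3$ and $q\ne1$. Let $\cG_1$ be $\PSU_q(n)$ or $\SU_q(n)$, with $n$ and
$q$ as in Theorem \ref{main} or Theorem \ref{mainSU}. Denote by $\cG_2$ the
monoidally equivalent quantum group of Kac type constructed there.

\begin{corollary}
The dual $\widehat\cG_2$ is an infinite unimodular discrete quantum group with
commutative fusion rules and with property (T).
\end{corollary}
\begin{proof}
By \cite{A1,A2}, the representation category of $\SU_q(n)$ has property (T) in
the sense of \cite{PV}. This property passes to full tensor subcategories of
finite index \cite[Section 5]{PV}, and hence to $\PSU_q(n)$. For a compact
quantum group of Kac type, property (T) of the representation category is
equivalent with property (T) of the dual \cite[Section 6]{PV}.
\end{proof}

In particular, $\widehat\cG_2$ is not amenable. Its Poisson boundaries can
nevertheless be computed. The quantum group $\cG_1$ is coamenable and has
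commutative fusion rules, and its canonical Kac subgroup is the maximal torus
$\mathbb T$, see \cite{To}. So \cite[Theorem 9.3]{DRVV} applies and gives the
following.

\begin{corollary}
Let $B$ be the von Neumann algebraic link algebra of $\cG_1$ and $\cG_2$. For
every generating probability measure $\mu$ on $\operatorname{Irred}(\cG_2)$,
the Poisson boundary $H^\infty(\widehat\cG_2,\mu)$ is $\cG_2$-equivariantly
isomorphic with $B^{\mathbb T}$.
\end{corollary}

\end{document}
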